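\documentclass[11pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\scal}{Scal}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\Id}{I}
\DeclareMathOperator{\dv}{div}
\newcommand{\ps}[2]{\left\langle #1,#2 \right\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}

\begin{document}

\title{Integrally pinched half-PIC manifolds and \\ a sharp characterization of $\CP$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a conformally invariant $L^2$ pinching of the self-dual Weyl
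curvature which implies the half-$PIC$ condition. We prove that a closed
4-manifold with $b_2\le1$ satisfying it is diffeomorphic to $\Sp^4$ or $\CP$.

This settles the case $b_2>0$ of a conjecture of Chang, Gursky and Zhang, with the
optimal constant, and extends the range of the Chang--Gursky--Yang sphere
theorem. The main step is to show that pinched Bach-flat metrics are
anti-self-dual.
\end{abstract}

\section{Introduction}

Let $(M,g)$ be a closed, connected, oriented Riemannian 4-manifold, with Euler
characteristic $\chi$, signature $\tau$ and Yamabe constant $Y(g)$. We denote by
$W_\pm$ the two halves of the Weyl operator and by $E$ the traceless Ricci
tensor. Their norms are Hilbert--Schmidt norms of endomorphisms. The metric is
$PIC_+$, or \emph{half-PIC}, if $\frac{\scal}{6}\Id-W_+>0$. Richard and Seshadri
\cite{rs} proved that this condition has a maximality property among Ricci flow
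invariant curvature cones, and they raised the problem of classifying half-$PIC$
manifolds up to diffeomorphism.

We address this problem under an integral form of the condition. Call $g$
\emph{half-pinched} if $Y(g)>0$ and
\begin{equation}\label{eq:pinch}
\int_M|W_+|^2<\frac{10\pi^2}{9}\,(2\chi+3\tau).
\end{equation}
This depends only on the conformal class, and has the following features (see
Section~\ref{sec:elem}):
\begin{enumerate}
\item In terms of the conformal invariant
$\kappa(g)=\int_M\big(\frac{\scal^2}{96}-\frac{|E|^2}{8}\big)$, which is the
integral of $\sigma_2$ of the Schouten tensor, \eqref{eq:pinch} reads
$\int_M|W_+|^2<\frac52\kappa(g)$.
\item A half-pinched metric is conformal to a $PIC_+$ metric. The manifold is
simply connected and negative definite, with $b_2\le3$.
\end{enumerate}
Two families of examples show the scope of the condition:
\begin{enumerate}
\item The standard metrics of $\Sp^4$ and $\CPb$ are half-pinched. So are the
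anti-self-dual metrics of Poon and LeBrun \cite{poon,leb} on sums of two or three
copies of $\CPb$. Among these manifolds only the sphere has a metric of positive
isotropic curvature, so the classification by Ricci flow with surgery
\cite{ham,ctz} does not reach the others.
\item K\"ahler--Einstein surfaces with positive scalar curvature satisfy
$\int|W_+|^2=\frac{4\pi^2}{3}(2\chi+3\tau)$ and have no $PIC_+$ metric. By a
theorem of Gursky \cite{gu1}, $\frac{4\pi^2}3$ is the exact threshold below which
$b_2^+$ must vanish. The constant in \eqref{eq:pinch} is five sixths of it.
\end{enumerate}

Our main result is the following.

\begin{thm}\label{thm:main}
A half-pinched 4-manifold with $b_2\le1$ is diffeomorphic to $\Sp^4$ or $\CPb$.
\end{thm}

Its proof occupies Section~\ref{sec:diff}. It has the following consequence for the
full Weyl tensor.

\begin{cor}\label{cor:cgz}
Let $(M,g)$ be a closed oriented 4-manifold with $Y(g)>0$.
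\begin{enumerate}
\item If $b_2(M)>0$ and $\int_M(|W_+|^2+|W_-|^2)<8\kappa(g)$, then $M$ is
diffeomorphic to $\CP$.
\item If $b_2(M)=0$ and $\int_M(|W_+|^2+|W_-|^2)<5\kappa(g)$, then $M$ is
diffeomorphic to $\Sp^4$.
\end{enumerate}
\end{cor}

The constant $8$ is optimal, since the Einstein product $\Sp^2\times\Sp^2$
achieves equality. The sphere theorem of Chang, Gursky and Yang \cite{cgy2} assumes
the same inequality with the constant $4$, for which $\CP$ is the borderline case.
It was generalized by Chen and Zhu \cite{cz} using positive isotropic curvature.
Chang, Gursky and Zhang \cite{cgz} conjectured that $\Sp^4$ and $\CP$ are the only
possibilities up to the constant $8$. When $b_2>0$ they proved this up to
homeomorphism, and they obtained a diffeomorphism with the constant $4(1+\eps)$ for
an unspecified small $\eps$. Part 1 of the corollary is their conjecture for
$b_2>0$.

The Fubini--Study metric is unstable under the Ricci flow, and we do not use that
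flow. Instead we decrease the Weyl energy, by means of the fourth order flows
studied by Streets \cite{str1} and Bour \cite{bour}. Bour used them to reprove the
sphere theorem under a stronger pinching, which rules out bubbles. Here bubbles are
allowed and have to be identified. This is done by the next result, proved in
Section~\ref{sec:rigid}. It is an analogue for Bach-flat metrics of the rigidity
of Einstein half-$PIC$ manifolds \cite{gl,rs}, and it needs no assumption on $b_2$.

\begin{thm}\label{thm:bach}
A half-pinched Bach-flat 4-manifold is anti-self-dual.
\end{thm}

The proof is a Bochner argument for the divergence of $W_+$, carried out in a
conformal metric whose scalar curvature satisfies a differential inequality. This
use of such an inequality goes back to Gursky \cite{gu2}. Gover and Gursky
\cite{gg} applied it to the deformation complex of an anti-self-dual metric, and
theirs is the closest argument we know. To handle $W_+\ne0$ we impose the
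inequality on a modified scalar curvature of the kind used in \cite{gl}.

We do not obtain a classification of all half-$PIC$ manifolds, and two nearer
questions also stay open. For half-pinched manifolds with $b_2=2$ or $3$,
bubbles such as the Eguchi--Hanson space can occur, and our argument would have to
be continued on orbifolds. For $b_2=0$, the conjecture of \cite{cgz} is not proved
here between the constants $5$ and $8$. That range would follow from our proof if
Theorem~\ref{thm:bach} held with Gursky's constant $\frac{4\pi^2}3$.

\section{First properties of half-pinched metrics}\label{sec:elem}

\subsection{Curvature integrals}

Throughout, $\Delta=\dv\nabla$ and
\[\rho=\tfrac14\scal,\qquad w(g)=\int_M|W_+|^2 .\]
The Gauss--Bonnet and signature formulas give
\begin{equation}\label{eq:gb}
w+2\kappa=2\pi^2(2\chi+3\tau),\qquad \int_M|W_-|^2=w-12\pi^2\tau .
\end{equation}
So \eqref{eq:pinch} is equivalent to $w<\frac52\kappa$. The Yamabe constant is the
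best constant in
\begin{equation}\label{eq:yam}
Y(g)\,\|u\|_{L^4}^2\le\mathcal E_g(u):=\int_M 6|\nabla u|^2+\scal u^2 .
\end{equation}
It is continuous in $g$, and it is at most $Y(\Sp^4)$, where $Y(\Sp^4)^2=384\pi^2$.
A Yamabe minimizer in $[g]$ has $\int\scal^2=Y(g)^2$. Evaluating $\kappa$ on it
gives
\begin{equation}\label{eq:ykappa}
Y(g)^2\ge96\,\kappa(g).
\end{equation}

\subsection{A conformal gauge}

The $Q$-curvature is given by
\[3Q=-\Delta\rho+\rho^2-\tfrac34|E|^2,\qquad\text{so that}\qquad
\int_M3Q=6\kappa .\]
For $\tilde g=e^{2\phi}g$ one has $2\tilde Qe^{4\phi}=2Q+P\phi$, where $P$ is the
Paneitz operator of $g$. We rely on the following facts.

\begin{thm}[\cite{cgy1,gu2}]\label{thm:cgy}
Suppose $Y(g)>0$ and $\kappa(g)>0$. Then:
\begin{enumerate}
\item $[g]$ contains a metric with $\ric>0$;
\item $[g]$ contains a metric with $\scal>0$ and $Q>0$;
\item $P$ is nonnegative and its kernel consists of the constants.
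\end{enumerate}
\end{thm}

The second statement is the case $\delta=\frac23$ of the regularized equation solved
in \cite{cgy1}.

\begin{prop}\label{prop:gauge}
Let $\gamma\ge1$, and suppose $Y(g)>0$ and $\gamma w(g)<4\kappa(g)$. Then there
are a metric in $[g]$ and a smooth function $m$ such that, in this metric,
\[m\ge\sqrt{\tfrac32}\,|W_+|,\qquad v:=\rho-m>0,\qquad
-\Delta v+\rho^2-\tfrac34|E|^2>\gamma m^2 .\]
\end{prop}

\begin{proof}
We may assume that $g$ has $\rho>0$ and $Q>0$. Put
$m=(\frac32|W_+|^2+\eta)^{1/2}$, with $\eta>0$ so small that
$\gamma\int m^2<6\kappa$. Choose a smooth function $\mu>\gamma m^2$ with
$\int\mu=6\kappa$. For $t\in[0,1]$ let $\mu_t=3(1-t)Q+t\mu$, and note that
$\mu_t>t^2m^2$. Consider the linear equation
\begin{equation}\label{eq:lin}
\tfrac32P\phi-2t\dv(m\nabla\phi)=\mu_t-3Q-t\Delta m .
\end{equation}
Since $m>0$, Theorem~\ref{thm:cgy} shows that the self-adjoint elliptic operator on
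the left has only the constants in its kernel. The right side has integral zero. So
there is a unique solution $\phi_t$ of mean zero. It depends continuously on $t$
in the smooth topology, and $\phi_0=0$.

Let $\tilde g=e^{2\phi_t}g$, $\tilde m=e^{-2\phi_t}m$ and
$v_t=\tilde\rho-t\tilde m$. We have
$e^{4\phi_t}\tilde\Delta\tilde m=\Delta m-2\dv(m\nabla\phi_t)$, so
\eqref{eq:lin} says that
\begin{equation}\label{eq:vt}
-\tilde\Delta v_t+\tilde\rho^2-\tfrac34|\tilde E|^2=e^{-4\phi_t}\mu_t .
\end{equation}
In particular $-\tilde\Delta v_t+v_t(\tilde\rho+t\tilde m)>0$, so the minimum of
$v_t$ cannot be zero. As $v_0>0$, it follows that $v_1>0$. Finally $|W_+|$ and $m$
scale in the same way, so the metric $\tilde g$ and the function $\tilde m$ at
$t=1$ have the required properties.
\end{proof}

\subsection{Topological consequences}

The next statement is essentially known \cite{gu1,cgz}.

\begin{prop}\label{prop:top}
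If $Y(g)>0$ and $w(g)<4\kappa(g)$, then $g$ is conformal to a $PIC_+$ metric.
Moreover $M$ is simply connected, $b_2^+(M)=0$ and $2\chi+3\tau=4-b_2>0$.
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:gauge} with $\gamma=1$. The eigenvalues of $W_+$ are at
most $\sqrt{2/3}\,|W_+|\le\frac23m$, so
$\frac{\scal}6\Id-W_+\ge\frac23v\Id>0$. By Theorem~\ref{thm:cgy}, $\pi_1(M)$ is finite.
The Bochner formula for self-dual forms gives $b_2^+=0$ for $M$ and for its
universal cover. Both therefore have $\chi+\tau=2$. Since $\chi+\tau$ is
multiplicative under coverings, $M$ is simply connected. The last assertion follows
from \eqref{eq:gb}.
\end{proof}

\section{The diffeomorphism type of half-pinched manifolds}\label{sec:diff}

This section proves Theorem~\ref{thm:main} and Corollary~\ref{cor:cgz}, using
Theorem~\ref{thm:bach} and three results from the literature. The first concerns the
scale invariant functional
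\[\mathcal F_\eps(g)=w(g)+\eps\int_M\scal^2,\qquad 0<\eps<\tfrac1{48}.\]
By \eqref{eq:gb}, $2\mathcal F_\eps$ differs by a topological constant from Bour's
functional $(1-\lambda)\int(|W_+|^2+|W_-|^2)+\frac\lambda2\int|E|^2$ with
$\lambda=48\eps$.

\begin{thm}[Bour \cite{bour}]\label{thm:bour}
The negative gradient flow of $\mathcal F_\eps$ has a maximal solution $g(t)$
starting from any metric on a closed 4-manifold $M$. Suppose $Y(g(t))$ is bounded
below by a positive constant. Then there are times $t_i$ for which one of the
following holds:
\begin{enumerate}
\item rescalings of $(M,g(t_i))$ converge in the pointed smooth topology to a
complete, noncompact, nonflat manifold which is Bach-flat and scalar-flat;
\item $g(t_i)$ converges smoothly, modulo diffeomorphisms, to a critical point of
$\mathcal F_\eps$ on $M$.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{tv1,tv2,str2,av}]\label{thm:ale}
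Let $(X,g)$ be an oriented 4-manifold which is Bach-flat and scalar-flat.
\begin{enumerate}
\item Suppose $X$ is complete and noncompact, $\int|\Rm|^2<\infty$, and
$\|u\|_{L^4}\le C\|\nabla u\|_{L^2}$ for all compactly supported $u$. Then $X$ has
finitely many ends. Each end is identified with the exterior of a ball in some
$\re^4/\Gamma$, with $\Gamma\subset SO(4)$ finite and acting freely on $\Sp^3$, so
that $\partial^k(g-\delta)=O(r^{-2-k})$ for all $k\ge0$.
\item Suppose $X$ is a punctured ball in $\re^4$, and
$\partial^k(g-\delta)=o(|y|^{-k})$ as $y\to0$ for all $k\geq0$. Then, after a change
of coordinates, $g$ extends smoothly across the puncture.
\end{enumerate}
\end{thm}

\begin{thm}[Poon \cite{poon}]\label{thm:poon}
A closed simply connected anti-self-dual manifold with positive scalar curvature and
signature $0$ or $-1$ is conformally equivalent to the round $\Sp^4$ or to $\CPb$
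with the Fubini--Study metric.
\end{thm}

From now on $(M,g_0)$ is half-pinched and $n=b_2(M)\le1$. By
Proposition~\ref{prop:top} we can fix $w_0$ with
\[w(g_0)<w_0<\tfrac{10\pi^2}9(4-n).\]
By \eqref{eq:gb} and \eqref{eq:ykappa}, every metric $g$ on $M$ with $w(g)\le w_0$
satisfies
\begin{equation}\label{eq:y0}
\kappa(g)\ge\tfrac{4\pi^2}9(4-n)\ge\tfrac{4\pi^2}3,\qquad
Y(g)^2\ge Y_0^2:=128\pi^2 .
\end{equation}

We first produce a Bach-flat limit of metrics on $M$.

\begin{lem}\label{lem:limit}
There are metrics $g_i$ on $M$ with
\begin{equation}\label{eq:good}
w(g_i)\le w_0,\qquad Y(g_i)\ge Y_0,\qquad\int_M\scal_{g_i}^2\le Y(g_i)^2+1,
\end{equation}
which converge in the pointed smooth topology to a complete, nonflat, Bach-flat
manifold $(X,g_\infty)$. The limit is either compact or scalar-flat.
\end{lem}

\begin{proof}
Let $I_\eps$ be the infimum of $\mathcal F_\eps$ over the metrics on $M$ with $Y>0$.
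Call $g$ \emph{$\eps$-minimal} if $Y(g)>0$ and
$\mathcal F_\eps(g)\le I_\eps+\eps^2$. We take $\eps$ so small that
$\mathcal F_\eps(g_0)+\eps^2\le w_0$. An $\eps$-minimal metric then has $w\le w_0$
and $Y\ge Y_0$. Comparing it with a Yamabe minimizer in its conformal class gives
$I_\eps\le w+\eps Y^2$, and hence $\int\scal^2\le Y^2+\eps$. So $\eps$-minimal
metrics satisfy \eqref{eq:good}.

Run the gradient flow from an $\eps$-minimal metric. Along it
$w\le\mathcal F_\eps\le w_0$, so by \eqref{eq:y0} the Yamabe constant cannot change
sign. Thus the flow consists of $\eps$-minimal metrics, and Theorem~\ref{thm:bour}
applies. If its first alternative occurs for some $\eps$, we are done.

Otherwise, for a sequence $\eps_i\to0$ there are $\eps_i$-minimal critical points
$g_i$ of $\mathcal F_{\eps_i}$. The trace of the Euler--Lagrange equation is
$\Delta\scal=0$, so the scalar curvature is constant. The equation then says that the
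Bach tensor is a fixed multiple of $\eps_i\scal E$. Rescale $g_i$ so that
$\max|\Rm|=1$, and take a point where the maximum is attained as base point.

Inequality \eqref{eq:yam} now gives a uniform Sobolev inequality. It follows that the
volumes of unit balls, and hence the injectivity radii, are bounded below. As the scalar
curvature is constant, the equation has the form $\Delta\ric=\Rm*\ric$ with bounded
coefficients. Elliptic estimates in harmonic coordinates then bound all derivatives of
the curvature. A subsequence therefore converges to a complete nonflat limit. It is
Bach-flat because $\eps_i\to0$, and its scalar curvature is constant and square
integrable. If it is noncompact it has infinite volume, so it is scalar-flat.
\end{proof}

Suppose that $X$ is noncompact. By \eqref{eq:gb} and \eqref{eq:good}, the integrals
$\int|\Rm_{g_i}|^2$ are bounded. Passing to the limit gives
\begin{equation}\label{eq:X}
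\int_X|\Rm|^2<\infty,\qquad\int_X|W_+|^2\le w_0,\qquad
Y_0\|u\|_{L^4}^2\le6\int_X|\nabla u|^2
\end{equation}
for compactly supported $u$. So the first part of Theorem~\ref{thm:ale} applies. For
large $R$, let $\Omega_R\subset X$ be the compact connected region obtained by
removing $\{r>R\}$ from each end. For $i$ large, depending on $R$, we regard
$\Omega_R$ as a subset of $M$ through the convergence. Since $M$ is simply
connected, each component of $\partial\Omega_R$ separates $M$.

\begin{lem}\label{lem:end}
If $X$ is noncompact, it has exactly one end, and the group $\Gamma$ of this end is
trivial.
\end{lem}

\begin{proof}
Fix $R$. The closure of $M\setminus\Omega_R$ is a disjoint union of regions $N_j$,
one for each end of $X$. The ends have infinite volume, so the $g_i$-volume of each
$N_j$ tends to infinity with $i$. Let $u$ vanish outside $N_j$, increase from $0$ to
$1$ across the collar $R\le r\le2R$, and equal $1$ on the rest of $N_j$. By
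\eqref{eq:yam} and H\"older's inequality,
\[Y(g_i)\,\|u\|_{L^4}^2\le CR^2+\|\scal_{g_i}\|_{L^2(N_j)}\,\|u\|_{L^4}^2 .\]
As $\|u\|_{L^4}\to\infty$, we get $\|\scal_{g_i}\|_{L^2(N_j)}\ge Y(g_i)-o(1)$. With
two ends this would give $\int\scal_{g_i}^2\ge2Y(g_i)^2-o(1)$, contradicting
\eqref{eq:good}.

Next apply the last inequality of \eqref{eq:X} to radial functions supported far out
in the end. Choosing them close to a dilate of the Euclidean Sobolev extremal gives
$Y_0\le Y(\Sp^4)|\Gamma|^{-1/2}$, that is, $|\Gamma|\le3$. The rational homology
sphere $\Sp^3/\Gamma$ cuts $M$ into two pieces. By the Mayer--Vietoris sequence both
have $b_1=0$, and their second Betti numbers add up to $n\le1$. One of them is thus a
rational homology ball. The order of $H_1$ of the boundary of a rational homology
4-ball is a perfect square, which excludes $|\Gamma|=2$ and $|\Gamma|=3$.
\end{proof}

Recall that the \emph{Burns metric} is the metric $G_p^2\,g_{FS}$ on
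$\CPb\setminus\{p\}$, where $G_p$ is the Green function of the conformal Laplacian.
It satisfies $\partial^k(g-\delta)=O(r^{-2-k})$ in inverted normal coordinates at $p$.

\begin{lem}\label{lem:burns}
If $X$ is noncompact, then $n=1$ and $g_\infty$ is homothetic to the Burns metric.
\end{lem}

\begin{proof}
Use the inverted coordinates $y=x/|x|^2$ on the end. The metric
$\hat g=|y|^4g_\infty$ satisfies $\partial^k(\hat g-\delta)=O(|y|^{2-k})$. It is
therefore of class $C^{1,1}$ across $y=0$, with bounded scalar curvature. On a small
ball, solve $-6\Delta_{\hat g}u+\scal_{\hat g}u=0$ with boundary value $1$. The
solution is positive and lies in $W^{2,q}$ for all finite $q$. Schauder estimates on
annuli give $\partial^ku=O(|y|^{1-k})$ for $k\ge1$. The metric $u^2\hat g$ is Bach-flat
and scalar-flat, and after division by $u(0)^2$ the second part of
Theorem~\ref{thm:ale} applies to it.

So $[g_\infty]$ extends to a smooth Bach-flat conformal structure on the one point
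compactification $\hat X=X\cup\{p\}$. Topologically $\hat X$ is a connected summand
of $M$. Hence it is simply connected, with $b_2^+=0$ and $b_2\le n$. A point has zero
capacity, so \eqref{eq:X} and conformal invariance give $Y(\hat X)\ge Y_0$. Also
\[w(\hat X)\le w_0<\tfrac{10\pi^2}9\big(4-b_2(\hat X)\big).\]
Thus $\hat X$ is half-pinched. By Theorems~\ref{thm:bach} and~\ref{thm:poon}, it is
conformally equivalent to $\Sp^4$ or $\CPb$ with its standard metric $g_{st}$.

Write $g_\infty=\varphi^2g_{st}$. Then $\varphi$ is a positive solution of the
conformal Laplace equation on $\hat X\setminus\{p\}$. By B\^ocher's theorem and the
invertibility of the conformal Laplacian, $\varphi$ is a multiple of $G_p$. On the
sphere this would make $g_\infty$ flat. So $\hat X=\CPb$ and $n=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $X$ is compact, it is diffeomorphic to $M$ and $g_\infty$ is half-pinched and
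Bach-flat. Theorems~\ref{thm:bach} and~\ref{thm:poon} then give the conclusion. By
Lemma~\ref{lem:burns}, this completes the proof when $n=0$.

It remains to treat $n=1$ with $X$ the Burns metric. We now define $r$ and
$\Omega_R$ using inverted normal coordinates at $p$, so that $\Omega_R$ is the
complement of a standard open ball in $\CPb$. Take $R$ large, and then $i$ large
depending on $R$. Let $N$ be obtained from $M$ by replacing $\Omega_R$ with the
Euclidean ball $\{r\le R\}$. It is simply connected and has $b_2=0$.

Give $N$ a metric $h$ which is Euclidean on $\{r\le R\}$, equals $g_i$ outside
$\{r\le2R\}$, and is interpolated by a cutoff function in between. Below, $o(1)$
denotes a quantity which tends to zero as $R\to\infty$. On the ball $\{r\le R^2\}$ we
have $|h-\delta|=o(1)$ and $\|\Rm_h\|_{L^2}=o(1)$. In particular
$w(h)\le w_0+o(1)<\frac{40\pi^2}9$.

We claim that $Y(h)>0$. Choose functions with $\zeta_1^2+\zeta_2^2=1$, such that
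$\zeta_1=1$ on $\{r\le2R\}$, $\zeta_1=0$ outside $\{r\le R^2\}$, and
$|\nabla\zeta_j|\le C/(r\log R)$. Then $\|\nabla\zeta_j\|_{L^4}=o(1)$. For any
function $u$ on $N$,
\[\mathcal E_h(u)=\mathcal E_h(\zeta_1u)+\mathcal E_h(\zeta_2u)
-6\int_Nu^2\big(|\nabla\zeta_1|^2+|\nabla\zeta_2|^2\big).\]
The Euclidean Sobolev inequality gives
$\mathcal E_h(\zeta_1u)\ge(Y(\Sp^4)-o(1))\|\zeta_1u\|_{L^4}^2$. Since $h=g_i$ on the
support of $\zeta_2$, we have $\mathcal E_h(\zeta_2u)\ge Y_0\|\zeta_2u\|_{L^4}^2$.
The triangle inequality in $L^2$ gives
$\|\zeta_1u\|_{L^4}^2+\|\zeta_2u\|_{L^4}^2\ge\|u\|_{L^4}^2$. Hence
$\mathcal E_h(u)\ge(Y_0-o(1))\|u\|_{L^4}^2$, which proves the claim.

So $(N,h)$ is half-pinched, and $N$ is diffeomorphic to $\Sp^4$ by the case $n=0$.
By the disc theorem, the closure of $M\setminus\Omega_R$ is then a standard ball.
Every diffeomorphism of $\Sp^3$ extends over the ball \cite{cerf}, so $M$ is
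diffeomorphic to $\CPb$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cgz}]
Orient $M$ so that $\tau\le0$. In both cases
$w\le\frac12\int(|W_+|^2+|W_-|^2)<4\kappa$, so Proposition~\ref{prop:top} applies.
With $n=b_2(M)$, formula \eqref{eq:gb} gives
\[\int_M(|W_+|^2+|W_-|^2)=2w+12\pi^2n,\qquad\kappa=\pi^2(4-n)-\tfrac12w .\]
In the first case the hypothesis becomes $6w<\pi^2(32-20n)$. This forces $n=1$ and
$w<2\pi^2<\frac{10\pi^2}3$. In the second case it becomes $w<\frac52\kappa$. In both
cases $g$ is half-pinched with $b_2\le1$, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Rigidity of Bach-flat half-pinched manifolds}\label{sec:rigid}

Here we prove Theorem~\ref{thm:bach}; nothing from Section~\ref{sec:diff} is used. We
write $W=W_+$ and use the notation $\omega_a,J_a,F_a$ of the Appendix. Pointwise
computations are made in a frame $(\omega_a)$ which is parallel at the point. A form
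with values in $\Lambda^2_+$ is written as a triple $\sigma=(\sigma_a)$, with
$|\sigma|^2=\sum|\sigma_a|^2$. If $d$ is the exterior covariant derivative, then
\begin{equation}\label{eq:d2}
(d^2\sigma)_c=\sum_{a,b}\epsilon_{abc}\,F_b\wedge\sigma_a .
\end{equation}

View $W$ as the self-dual 2-form $u_a=\sum_bW_{ab}\omega_b$, and let $\psi=d^*u$.
Identifying 1-forms with vectors, we have $\psi_a=-\sum_bJ_b\nabla W_{ab}$. Since $W$
is symmetric and traceless,
\begin{equation}\label{eq:constraint}
\sum_aJ_a\psi_a=0 .
\end{equation}
Also $d^*\psi=\pm*d^2u=0$. Indeed, in a frame diagonalizing $W$ we have
$F_b\wedge u_a=0$ for $a\ne b$.

Let $d^\pm\psi$ be the self-dual and anti-self-dual parts of $d\psi$. As $u$ is
self-dual, $(dd^*+d^*d)u=2d^+\psi$. Write this form as $\sum_bZ_{ab}\omega_b$, so that
$|Z|^2=2|d^+\psi|^2$. The Weitzenb\"ock formula for $W_+$ (see \cite{der} and
\cite[16.73]{bes}) gives
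\begin{equation}\label{eq:weitz}
\ps ZW=\ps{\nabla^*\nabla W}{W}+2\rho|W|^2-6\tr W^3 .
\end{equation}

The Bach equation gives an upper bound for $Z$ which does not involve $W_-$.

\begin{lem}\label{lem:Z}
If $(M,g)$ is closed and Bach-flat and $\rho\ge\sqrt{3/2}\,|W|$, then
\[\int_M|Z|^2\le\int_M|W|^2|E|^2 .\]
\end{lem}

\begin{proof}
Put $K^\pm=\sum\epsilon_{abc}F_b^\pm(\psi_a,\psi_c)$. We have
$\ric=\rho g+E$ and $d^*\psi=0$, so the Bochner formula for the bundle valued 1-form
$\psi$ reads
\[\int|d^+\psi|^2+|d^-\psi|^2
=\int|\nabla\psi|^2+\rho|\psi|^2+\sum_aE(\psi_a,\psi_a)+K^++K^- .\]
By Stokes' theorem $\int\sum d\psi_c\wedge d\psi_c=\int\sum\psi_c\wedge(d^2\psi)_c$.
With \eqref{eq:d2} this gives
\[\int|d^-\psi|^2-|d^+\psi|^2=\int K^+-K^- .\]
Add twice the second identity to the first. By \eqref{eq:constraint} and
Lemma~\ref{lem:alg1}, the terms containing $E$ cancel, and we obtain
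\begin{equation}\label{eq:key}
\int3|d^-\psi|^2-|d^+\psi|^2
=\int|\nabla\psi|^2+2\rho|\psi|^2-6W(\psi,\psi)\ge\int|\nabla\psi|^2 .
\end{equation}
The last step uses $6W(\psi,\psi)\le\sqrt6\,|W||\psi|^2\le2\rho|\psi|^2$.

Let $T_a$ be the endomorphism $X\mapsto(\nabla_X\psi)_a$. Differentiating
\eqref{eq:constraint} gives $\sum J_aT_a=0$. By the first part of
Lemma~\ref{lem:alg2}, $|\nabla\psi|^2\ge\frac12|d^+\psi|^2+\frac34|d^-\psi|^2$.
Inserting this in \eqref{eq:key} yields
\begin{equation}\label{eq:Zd}
\int|Z|^2=2\int|d^+\psi|^2\le3\int|d^-\psi|^2 .
\end{equation}

Finally, a metric is Bach-flat if and only if
$(\nabla^k\nabla^l+\frac12\ric^{kl})W_{ikjl}=0$, where only the self-dual part of
the Weyl tensor appears \cite{der}. We have
$W_{ikjl}=\frac12\sum W_{ab}(\omega_a)_{ik}(\omega_b)_{jl}$, and therefore
\[\nabla^k\nabla^lW_{ikjl}=\tfrac12\sum_a\ps{T_aJ_ae_i}{e_j},\qquad
\tfrac12\ric^{kl}W_{ikjl}=-\tfrac14\sum_{a,b}W_{ab}\ps{J_bEJ_ae_i}{e_j}.\]
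So the Bach equation is $2\sum T_aJ_a=\sum W_{ab}J_bEJ_a$. The second part of
Lemma~\ref{lem:alg2} gives $3|d^-\psi|^2\le|W|^2|E|^2$, and the lemma follows from
\eqref{eq:Zd}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bach}]
Since $w<\frac52\kappa$, Proposition~\ref{prop:gauge} applies with $\gamma=\frac85$.
Bach-flatness is conformally invariant, so we may work in the metric it provides. We
will show that the inequality of Lemma~\ref{lem:Z} is strictly reversed unless $W=0$.

We have $6\tr W^3\le\sqrt6\,|W|^3\le2m|W|^2$, so \eqref{eq:weitz} gives
\[\ps ZW\ge-\tfrac12\Delta|W|^2+2v|W|^2 .\]
Multiply by $v>0$ and integrate by parts. Together with
$|Z|^2\ge\frac83v\ps ZW-\frac{16}9v^2|W|^2$, this gives
\begin{equation}\label{eq:low}
\int|Z|^2\ge\tfrac43\int|W|^2\big(-\Delta v+\tfrac83v^2\big).
\end{equation}
Since $\rho=v+m$, the differential inequality of Proposition~\ref{prop:gauge} yields
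\begin{align*}
-\Delta v+\tfrac83v^2&>\tfrac34|E|^2+\tfrac85m^2-(v+m)^2+\tfrac83v^2\\
&=\tfrac34|E|^2+\tfrac1{15}(3m-5v)^2\ \ge\ \tfrac34|E|^2 .
\end{align*}
If $W$ is not identically zero, \eqref{eq:low} therefore gives
$\int|Z|^2>\int|W|^2|E|^2$. As $\rho>m\ge\sqrt{3/2}\,|W|$, this contradicts
Lemma~\ref{lem:Z}.
\end{proof}

\appendix

\section{Quaternions and $\Lambda^2_+$-valued forms}

This appendix contains the linear algebra used in Section~\ref{sec:rigid}. We
identify a 2-form $\omega$ on $\re^4$ with the skew endomorphism $J$ given by
$\omega(X,Y)=\ps{JX}Y$. Choose orthogonal bases $(\omega_a)$ of $\Lambda^2_+$ and
$(\bar\omega_c)$ of $\Lambda^2_-$ whose elements have squared norm $2$. The
corresponding endomorphisms $J_a$ and $\bar J_c$ are complex structures, each $J_a$
commutes with each $\bar J_c$, and we arrange that $J_1J_2=J_3$. The sixteen
endomorphisms
\[\Id,\qquad J_b,\qquad\bar J_c,\qquad J_b\bar J_c\]
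are orthogonal, each with squared norm $4$. The last nine span the traceless symmetric
endomorphisms.

Let $F_a$ be the image of $\omega_a$ under the curvature operator, normalized to be
the identity on the unit sphere. Its self-dual and anti-self-dual parts are
\[F_a^+=\tfrac\rho3\,\omega_a+\sum_bW_{ab}\omega_b,\qquad
F_a^-=\tfrac12(EJ_a+J_aE).\]
We may assume that $W$ is diagonal, with eigenvalues $\lambda_a$. These satisfy
$\sum\lambda_a=0$ and hence $\lambda_a^2\le\frac23|W|^2$.

\begin{lem}\label{lem:alg1}
Let $\psi_1,\psi_2,\psi_3\in\re^4$ satisfy $\sum J_a\psi_a=0$. Put
$K^\pm=\sum\epsilon_{abc}F_b^\pm(\psi_a,\psi_c)$ and
$W(\psi,\psi)=\sum\lambda_a|\psi_a|^2$. Then
\[K^+=\tfrac\rho3|\psi|^2-2W(\psi,\psi),\qquad K^-=\sum_aE(\psi_a,\psi_a),\qquad
|W(\psi,\psi)|\le\tfrac1{\sqrt6}|W||\psi|^2 .\]
\end{lem}

\begin{proof}
Let $x_a=J_a\psi_a$, so that $x_1+x_2+x_3=0$. The term $b=3$ of $K^+$ is
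$\frac\rho3+\lambda_3$ times
\[2\ps{J_1J_2\psi_2}{\psi_1}=-2\ps{x_1}{x_2}=|\psi|^2-2|\psi_3|^2 .\]
Summing over $b$ gives the first formula.

For the second, by linearity and symmetry we may assume $E=J_3\bar J_c$. Then $E$
commutes with $J_3$ and anticommutes with $J_1$ and $J_2$. So $F_1^-=F_2^-=0$ and
\[K^-=2\ps{EJ_1J_2\psi_2}{\psi_1}=2E(x_1,x_2)
=E(x_3,x_3)-E(x_1,x_1)-E(x_2,x_2)=\sum_aE(\psi_a,\psi_a).\]

Finally, restrict the quadratic form $\sum\lambda_a\xi_a^2$ on $\re^3$ to the plane
$\sum\xi_a=0$. The restriction has trace $0$ and squared norm $\frac13|W|^2$, so its
eigenvalues are $\pm|W|/\sqrt6$. Apply this to each of the four coordinates of
$(x_1,x_2,x_3)$.
\end{proof}

\begin{lem}\label{lem:alg2}
Let $T_1,T_2,T_3$ be endomorphisms of $\re^4$ with $\sum J_aT_a=0$, and let
$\alpha_a(X,Y)=\ps{T_aX}Y-\ps{T_aY}X$.
\begin{enumerate}
\item We have $\sum|T_a|^2\ge\frac12|\alpha^+|^2+\frac34|\alpha^-|^2$.
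\item If $2\sum T_aJ_a=\sum\lambda_aJ_aEJ_a$, then
$3|\alpha^-|^2\le|W|^2|E|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $T_a=\sum_c\beta_{ac}\bar J_c+\sum_{b,c}s_{abc}J_b\bar J_c$ modulo the span of
$\Id$ and the $J_b$. The skew part of $T_a$ corresponds to $\frac12\alpha_a$, so
\[|\alpha^-|^2=8|\beta|^2,\qquad
\sum|T_a|^2\ge\tfrac12|\alpha^+|^2+\tfrac12|\alpha^-|^2+4|s|^2 .\]
The coefficient of $J_d\bar J_c$ in $\sum J_aT_a=0$ gives
\begin{equation}\label{eq:beta}
\beta_{dc}+\sum_{a,b}\epsilon_{abd}\,s_{abc}=0 .
\end{equation}
For instance $\beta_{3c}=s_{21c}-s_{12c}$, so
$s_{12c}^2+s_{21c}^2\ge\frac12\beta_{3c}^2$. Summing such inequalities gives
$4|s|^2\ge2|\beta|^2=\frac14|\alpha^-|^2$, which proves the first part.

For the second part write $E=\sum e_{dc}J_d\bar J_c$, so that $|E|^2=4|e|^2$. By
\eqref{eq:beta}, the coefficient of $J_d\bar J_c$ in $\sum T_aJ_a$ is
$\beta_{dc}-\sum\epsilon_{abd}s_{abc}=2\beta_{dc}$. On the other hand
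$\sum_a\lambda_aJ_aJ_dJ_a=-2\lambda_dJ_d$. The hypothesis therefore gives
$\beta_{dc}=-\frac12\lambda_de_{dc}$, and
\[|\alpha^-|^2=2\sum_{d,c}\lambda_d^2e_{dc}^2\le\tfrac43|W|^2|e|^2
=\tfrac13|W|^2|E|^2 .\qedhere\]
\end{proof}

\end{document}
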